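\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\lle}{\preccurlyeq}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}
\DeclareMathOperator{\arsinh}{arsinh}
\DeclareMathOperator{\tr}{tr}

\title{Twists of cusp forms: bounds beyond the Weyl exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\phi$ be a holomorphic or Maass newform of any level and nebentypus, and let $\chi$ be a primitive character of conductor $q$. We bound $L(s,\phi\otimes\chi)$ on the critical line with exponents smaller than $1/3$. We obtain $q^{24/73+\ep}$ for smooth square-free $q$, and $q^{25/76+\ep}$ for the powers of a fixed prime $p\geq 5$. For every square-free $q$ we obtain $(q|s|)^{25/76+\ep}$ in the range $|s|\geq q^{5/14}$.
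\end{abstract}

\maketitle

\section{Overview}

We shall go below the Weyl exponent for character twists of a modular $L$-function. Let $\phi$ be a primitive holomorphic or weight zero Maass cusp form of level $N$ and nebentypus $\omega$, with normalized Hecke eigenvalues $\lambda(n)$. We denote its weight by $1+2i\mu$ in the first case and its Laplacian eigenvalue by $1/4+\mu^2$ in the second. Throughout, $\chi$ is a primitive character whose conductor $q$ is prime to $N$, and
\[\Re s=1/2,\qquad C=q|s|.\]
Implied constants may depend on $\ep$, and they depend at most polynomially on $N$ and $|\mu|$.

\begin{theorem}\label{Th1}
\textup{(a)} If $q$ is square-free, then
\[L(s,\phi\otimes\chi)\ll C^{25/76+\ep}+q^{3/8+\ep}|s|^{1/5+\ep}.\]
The first term dominates for $|s|\geq q^{5/14}$.

\textup{(b)} If $q$ is square-free and has no prime factor above $q^\eta$, then
\[L(s,\phi\otimes\chi)\ll_s q^{24/73+\eta/6+\ep}.\]

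\textup{(c)} If $q$ is a power of a prime $p\geq 5$, then
\[L(s,\phi\otimes\chi)\ll_{p,s}q^{25/76+\ep}.\]
\end{theorem}

Note that $25/76=1/3-1/228$ and $24/73=1/3-1/219$. The first two parts come from a more flexible statement.

\begin{theorem}\label{Th2}
Let $q=kQ$, where $Q$ is square-free and prime to $k$, and put $K=k|s|$.

\textup{(a)} If $K\leq Q^{1/2}$, then for any integer $r\geq 2$,
\[L(s,\phi\otimes\chi)\ll_r C^\ep\Bigl(Q^{\frac38}K^{\frac{r-1}{4r-2}}+Q^{\frac{r+2}{4r+4}}K^{\frac{r}{2r+2}}\Bigr).\]

\textup{(b)} If $K\geq Q^{5/14}$ and $k\leq C^{2/19}$, then $L(s,\phi\otimes\chi)\ll C^{25/76+\ep}$.
\end{theorem}

Theorem~\ref{Th1}(a) follows by taking $k=1$ and $r=3$. For Theorem~\ref{Th1}(b) we take $r=4$ and a divisor with $q^{21/73-\eta}<k\leq q^{21/73}$. The case $r=3$ saves a power over $C^{1/3}$ in the whole range $Q^{5/16+\ep}<K<Q^{1/2-\ep}$. For fixed $s$ it gives, for example, the exponent $1/3-1/480$ for all square-free $q$ with a divisor in $[q^{1/4},q^{3/10}]$. These moduli have positive lower density.

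Harcos \cite[Theorem 4.1]{Ha} proved the bound $|s|^{1+\ep}q^{1/2-1/54+\ep}$. The Burgess exponent $3/8$ in $q$ is due to Bykovski\u\i\ \cite{By} and Blomer--Harcos \cite{BH1}. Hybrid versions were given by Fan--Sun \cite{FS}, with $q^{3/8}|s|^{1/3}$, and over number fields by Yang \cite{Ya}. The Weyl exponent $1/3$ was reached in the $s$-aspect by Good \cite{Go}, for quadratic characters at the central point by Conrey--Iwaniec \cite{CI}, for prime powers by Blomer--Mili\'cevi\'c \cite{BM} (see also \cite{GLQ}), and for moduli with a prime factor of size about $q^{2/3}$ by Lin--Michel \cite{LM}. The only smaller exponent for general cusp forms that we know of is $1/3-1/174$, in a preprint of Holowinsky, Munshi, Sharma and Streipel \cite{HMSS}. It concerns the case $N=q=1$, where it is stronger than our result. We do not obtain the Weyl bound for all moduli: for prime $q$ and fixed $s$, Theorem~\ref{Th1}(a) reduces to the Burgess bound.

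Theorem~\ref{Th2} is proved in Sections~\ref{afe} through \ref{opt}. We begin with Bykovski\u\i's amplification of $\phi$ inside a larger spectral family (cf.\ \cite{BH1,FKM,Ya}). The family is enlarged by the level $Q$ as in \cite{LM}, and at the Archimedean place as in \cite{JM}. The off-diagonal terms are shifted convolution sums, in which the shifts come from the amplifier and are very short. Bounding these sums trivially leads at best to the Weyl exponent. Our new step, in Section~\ref{shift}, is to cut them into small matrices and to prove that on average these have nearly the operator norm of a random matrix. This makes the amplifier cheap enough to compensate for an oversized family. High moments over short blocks go back to Burgess, and traces of matrix powers were recently applied to Kloosterman sums by Pascadi and Blomer--Pascadi (see \cite{BP}). In two of our three cases we meet a spacing problem of Bombieri--Iwaniec type \cite{BI}, which is solved by decoupling. Prime powers are treated in Section~\ref{powers}, and the input from algebraic geometry is supplied in Section~\ref{hyper}.

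\section{Approximate functional equation}\label{afe}

We write $A\lle B$ for $A\ll C^\ep B$. In this section and the next, $q=kQ$ is an arbitrary factorization.

By complex conjugation we can assume that $t=\Im s\geq 0$. The approximate functional equation \cite[Section 4.2]{Ha} and a dyadic partition of unity reduce our task to bounding
\[S=\sum_{n\geq 1}\frac{\lambda(n)\chi(n)}{\sqrt n}\Bigl(\frac nZ\Bigr)^{-it}V\Bigl(\frac nZ\Bigr),\qquad 1/2\leq Z\lle C,\]
where $V$ is supported in $[1,2]$ and $V^{(j)}\ll_j 1$. If $t$ is smaller than a large absolute constant $t_0$, we replace it by $t_0$ and modify $V$ accordingly. Hence $t\geq t_0$ and $t\asymp|s|$. The Rankin--Selberg bound gives
\begin{equation}\label{triv}|S|^2\lle Z.\end{equation}

We shall express $S$ by inner products on $\Gamma\backslash G$, where $G=\SL_2(\RR)$ and $\Gamma=\Gamma_0(NQ)$. Put
\[n(x)=\mat1x01,\qquad a(y)=\mat{y^{1/2}}00{y^{-1/2}},\qquad \bar n(z)=\mat10z1.\]
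In the coordinates $n(x)a(y)\bar n(z)$ the Haar measure is $y^{-2}dx\,dy\,dz$. Matrices of positive determinant are mapped to $G$ by rescaling.

We use the following facts about the Kirillov model (see \cite[Section 2]{BH2}). For each $W\in C_c^\infty(0,\infty)$, the representation of $G$ generated by $\phi$ contains a smooth vector $\Phi_W$ such that
\[\Phi_W(n(x)a(y))=\sum_{n\geq1}\frac{\lambda(n)}{\sqrt n}W(ny)e(nx),\qquad
\int_{\Gamma\backslash G}|\Phi_W|^2\lle Q\int_0^\infty|W(y)|^2\frac{dy}y.\]
The right derivatives along $a(e^u)$ and $\bar n(z)$ act on $W$ by $y\partial_y$ and $\frac{i}{2\pi}\bigl(y\partial_y^2+(\frac14+\mu^2)y^{-1}\bigr)$.

Fix a real function $w\in C_c^\infty(-\infty,0)$ that equals $1$ on $[-1,-1/20]$. By stationary phase,
\[t^{1/2}\int|x|^{it}w(x)e(txy)\,dx=y^{-it}\tilde w(y),\qquad 1\leq y\leq 2,\]
with $|\tilde w|\asymp1$ and $\tilde w^{(j)}\ll_j1$. We set $W=V/\tilde w$ and
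\[\sigma_u=\mat1u0q,\qquad \rho=qt/Z,\qquad g_u=\sigma_ua(\rho)=n(u/q)a(t/Z).\]
Expanding $\chi$ into additive characters, we get
\[|S|=\Bigl(\frac tq\Bigr)^{1/2}\biggl|\sum_{u\bmod q}\bar\chi(u)\int|x|^{it}w(x)\Phi_W\bigl(g_un(x)a(1/t)\bigr)\,dx\biggr|.\]

Next we introduce a parameter $1\leq\tau\leq t$ and put $D=t/\tau$. Let $J$ be a large absolute even integer. There are $\eta_0,\eta_1\in C_c^{J-2}(\RR)$ such that $f(0)=\int(\eta_0f+\eta_1f^{(J)})$ for all smooth $f$; for $\eta_1$ we can take a smooth truncation of $x_+^{J-1}/(J-1)!$. We apply this identity first along $a(e^u)$ and then along $\bar n(z/D)$. It expresses $\Phi_W(g)$ as a sum of four integrals
\[\iint h_*(y,z)\Phi\bigl(ga(y)\bar n(z/D)\bigr)\frac{dy\,dz}{y^2}.\]
Here $h_*$ is a fixed compactly supported $C^{J-2}$ function on $(0,\infty)\times\RR$, and $\Phi$ is a derivative of $\Phi_W$ satisfying $\|\Phi\|^2\lle Q$. Define
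\[h\bigl(n(x)a(y)\bar n(z)\bigr)=t^{-1/2}D\,|x|^{it}w(x)h_*(ty,Dz),\]
and $h=0$ elsewhere on $G$. Denoting by $a_\gamma$ the upper left entry of $\gamma$, we form the Poincar\'e series
\[\Psi(g)=\sum_{u\bmod q}\chi(u)\sum_{\gamma\in\Gamma}\omega(a_\gamma)\bar h(g_u^{-1}\gamma g).\]
By unfolding, one of the four pairs $(\Phi,h_*)$ satisfies
\begin{equation}\label{period}S\ll q^{-1/2}|\langle\Phi,\Psi\rangle|.\end{equation}

\section{Amplification}\label{amp}

For $(\ell,qN)=1$, let $\mathcal M_\ell$ be the set of integral matrices of determinant $\ell$ with lower left entry divisible by $NQ$. The Hecke operators
\[T_\ell F(g)=\ell^{-1/2}\sum_{\gamma\in\Gamma\backslash\mathcal M_\ell}\omega(a_\gamma)F(\gamma g)\]
satisfy $T_\ell\Phi=\lambda(\ell)\Phi$, $T_\ell^*=\bar\omega(\ell)T_\ell$, and $T_mT_n=\sum_{d\mid(m,n)}\omega(d)T_{mn/d^2}$. For $1\leq M\ll C$ our amplifier is
\[\mathcal A=\sum_{n\leq M,\ (n,qN)=1}\varepsilon_nT_n,\qquad|\varepsilon_n|=1,\quad\varepsilon_n\lambda(n)=|\lambda(n)|.\]

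Its eigenvalue on $\Phi$ is $\gg MC^{-\ep}$. Indeed, the Dirichlet series of $|\lambda(n)|^2$ over $(n,qN)=1$ equals $\zeta(z)L(z,\mathrm{Ad}\,\phi)/\zeta(2z)$ without the Euler factors at $qN$. The lower bound for its residue \cite{HL} and a contour shift to $\Re z=3/4$ show that the corresponding sum of $|\lambda(n)|^2$ is $\gg MC^{-\ep}$. (For $M\lle1$ the term $n=1$ suffices.) H\"older's inequality and the known bound $\sum_{n\leq M}|\lambda(n)|^4\ll M^{1+\ep}$, which follows from \cite{GJ,Li}, give the claim.

The Hecke relations show that $\mathcal A\mathcal A^*$ is a combination of the $T_\ell$ with $\ell\leq M^2$, whose coefficients are $\lle M/\sqrt\ell$. Another unfolding gives
\[\langle T_\ell\Psi,\Psi\rangle=\ell^{-1/2}\sum_{u,u'\bmod q}\bar\chi(u)\chi(u')\sum_{\gamma'\in\mathcal M_\ell}\omega(a_{\gamma'})\kappa(g_{u'}^{-1}\gamma'g_u),\]
where $\kappa(\gamma)=\int_G\bar h(\gamma g)h(g)\,dg$. Let $q/\de$ be the greatest common divisor of $q$ and the lower left entry of $\gamma'$. Writing $\gamma=\mat abcd=\de\sigma_{u'}^{-1}\gamma'\sigma_u$, we have
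\[\gamma'=\begin{pmatrix}(a+cu')/\de&(b-au+du'-cuu')/(\de q)\\ qc/\de&(d-cu)/\de\end{pmatrix}.\]
Thus $\de\mid k$, and $\gamma$ runs through the integral matrices with
\begin{equation}\label{cond}ad-bc=\de^2\ell,\qquad N\mid c,\qquad(c,\de)=1.\end{equation}
The sum over $u$ and $u'$ becomes
\[\KK_\de(\gamma)=\sum_{\substack{u,u'\bmod q\\ \de\mid a+cu',\ \de\mid d-cu\\ \de q\mid b-au+du'-cuu'}}\bar\chi(u)\chi(u'),\]
and the argument of $\kappa$ becomes
\[\gamma^\flat=\frac1{\de\sqrt\ell}\begin{pmatrix}a&b/\rho\\ \rho c&d\end{pmatrix}.\]
We apply the inequality $|\langle\mathcal A\Phi,\Psi\rangle|^2\leq\|\Phi\|^2\langle\mathcal A\mathcal A^*\Psi,\Psi\rangle$ in \eqref{period}, and conclude that
\begin{equation}\label{main}
|S|^2\lle\frac{|\Sigma|}{kMX},\qquad
\Sigma=\sum_{X\leq\ell<2X}x_\ell\sum_{\gamma\text{ as in \eqref{cond}}}\omega(a)\KK_\de(\gamma)\kappa(\gamma^\flat).
\end{equation}
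This holds for some $\de\mid k$, some integer $1\leq X\leq M^2$, and some coefficients $|x_\ell|\leq1$ supported on $(\ell,qN)=1$.

The sum $\KK_\de$ factors over the prime powers $p^\nu\parallel q$. In local formulae $\chi$ denotes the component at $p$. For $p\nmid\de$ we solve for $u'$, and the local factor is
\begin{equation}\label{loc1}\sideset{}{^*}\sum_{u\bmod p^\nu}\chi(a-b\bar u)\bar\chi(d-cu).\end{equation}
For $p^f\parallel\de$ with $f\geq1$, it vanishes unless $p\nmid abcd$. In that case we put $a+cu'=\de aA$ and $d-cu=\de dB$. Since
\[c(b-au+du'-cuu')=(a+cu')(d-cu)-\de^2\ell,\]
the local factor is
\begin{equation}\label{loc2}\chi(-a)\bar\chi(d)\sum_{\substack{A,B\bmod p^{\nu-f}\\ AB\equiv\ell\,\overline{ad}}}\chi(1-\de A)\bar\chi(1-\de B).\end{equation}

\section{Separating variables}\label{sep}

We say that a function of $\gamma$ has \emph{cost} $B$ if it is an integral of products $\theta_1(a,d)\theta_2(b,c)\theta_3(\ell)$, with $|\theta_j|\leq1$, against a measure of total variation at most $B$. Costs are multiplicative. We shall repeatedly use a consequence of Plancherel's theorem: on a locally compact abelian group, $f_1*f_2$ is an integral of characters against a measure of total variation at most $\|f_1\|_2\|f_2\|_2$.

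For $p\parallel q$ we define
\[H_p(m,n)=p^{-1/2}\sideset{}{^*}\sum_{u\bmod p}\chi(1-\bar u)\bar\chi(1-un\bar m)\qquad\text{if }p\nmid mn(m-n),\]
and $H_p(m,n)=0$ otherwise. We extend the notation multiplicatively in $p$. By Lemma~\ref{Lhyp} below, $H_p$ is real and $|H_p|\leq2$.

\begin{lemma}\label{Larith}
Let $Q$ be square-free and prime to $k$. Fix the greatest common divisors of $a,b,c,d$ with $Q$, and put
\[m_0=(a,Q)(d,Q),\qquad n_0=(b,Q)(c,Q),\qquad Q'=Q/(m_0n_0,Q).\]
Then $\KK_\de(\gamma)$ is $H_{Q'}(ad,bc)$ times a function of cost $\lle(k/\de)(Q'm_0n_0)^{1/2}$.
\end{lemma}

\begin{proof}
The sum in \eqref{loc2} is a convolution evaluated at $\ell\,\overline{ad}$, so it has cost $p^{\nu-f}$. If $p\mid k$ and $p\nmid\de$, we write $a\equiv a_0a'\pmod{p^\nu}$ with $a_0\mid p^\nu$ and a unit $a'$, and similarly for $b,c,d$. Then \eqref{loc1} equals
\[\chi(a')\bar\chi(d')\sideset{}{^*}\sum_u\chi(a_0-b_0\bar u)\bar\chi\bigl(d_0-c_0u\,b'c'\overline{a'd'}\bigr).\]
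For each of the $(\nu+1)^4$ choices of $(a_0,b_0,c_0,d_0)$ this is a convolution, of cost $p^\nu$.

Now let $p\mid Q$. If $p\nmid abcd$, then \eqref{loc1} equals $\chi(a)\bar\chi(d)p^{1/2}H_p(ad,bc)$. If $p\mid bc$, it equals $\chi(a)\bar\chi(d)$ times $p-1$ or $-1$, according as $p$ divides both $b$ and $c$ or only one of them. If $p$ divides only $a$, only $d$, or both, then it equals, respectively,
\[\chi(-bc)\bar\chi^2(d)\sum_v\bar\chi(v-v^2),\qquad\bar\chi(-bc)\chi^2(a)\sum_v\chi(v-v^2),\qquad\chi(b)\bar\chi(c)\sideset{}{^*}\sum_v\bar\chi^2(v).\]
So if $p$ divides exactly $j\geq1$ entries, the cost is at most $p^{j/2}$.
\end{proof}

By a \emph{box} we mean a set of matrices each of whose entries lies in a given positive or negative dyadic interval. The entries of $\gamma^\flat$ vary by bounded factors on a box. We let $\Lambda\geq1$ be the order of magnitude of $1+|c^\flat|$, and we discard the boxes on which $\kappa(\gamma^\flat)$ vanishes identically. Let $\Lambda_0$ be a large absolute constant.

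\begin{lemma}\label{Larch}
In terms of the entries of $\gamma=\mat abcd\in G$, the kernel $\kappa$ is supported on $c\ll\tau$ and $a,b,d\ll1+|c|$. Moreover:

\textup{(a)} We have $\kappa(\gamma)\ll D(1+t|bc|)^{-1/3}$. If $bc=0$, then $\kappa(\gamma)\ll D(1+t|b+c|)^{-1}$.

\textup{(b)} On any box, $\kappa(\gamma^\flat)$ has cost $O(D/\Lambda)$.

\textup{(c)} On a box with $\Lambda\geq\Lambda_0$ we have $-a^\flat d^\flat\asymp\Lambda^2$, and $\kappa(\gamma^\flat)$ is
$\exp\bigl(\pm2it\arsinh|a^\flat d^\flat|^{-1/2}\bigr)$
times a function of cost $O\bigl(D(t\Lambda)^{-1/2}\bigr)$.
\end{lemma}

\begin{proof}
We drop the symbol $\flat$. If $j=cx+d>0$, then
\[\gamma\,n(x)a(y)\bar n(z)=n(\gamma x)a(y/j^2)\bar n(z+cy/j).\]
It follows that
\begin{equation}\label{kap}\kappa(\gamma)=D\int\Bigl|\frac x{\gamma x}\Bigr|^{it}w(x)w(\gamma x)\,\Omega(cx+d,c/\tau)\,dx,\end{equation}
where $\Omega$ is a fixed compactly supported $C^{J-2}$ function on $(0,\infty)\times\RR$. On the support, $-x$, $-\gamma x$ and $j$ are $\asymp1$. The identities
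\[d=j-cx,\qquad a=c\cdot\gamma x+1/j,\qquad b=j\cdot\gamma x-ax\]
give the stated support. They also show that $|a|\asymp|d|\asymp|c|$ and $ad<0$ when $|c|$ is large.

(a) The amplitude in \eqref{kap} has bounded variation. The derivative of $\log|x/\gamma x|$ is
\[\frac{R(x)}{x(ax+b)(cx+d)},\qquad R(x)=acx^2+2bcx+bd,\]
and the denominator has size $\asymp1$. The set of $x\ll1$ with $|R(x)|\leq\eta$ has measure $\ll(\eta/|bc|)^{1/2}$. By the first derivative test, its complement contributes $O(1/t\eta)$ to the integral. We choose $\eta=(|bc|/t^2)^{1/3}$. If $bc=0$, then $|R(x)|\asymp|b+c|$ on the support, and the first derivative test suffices.

(b) Put $j'=a+b/x$, so that $\gamma x=xj'/j$. Let $E_1$ and $E_2$ be the sets of values taken by $cx/d$ and $b/(ax)$, when $\gamma$ lies in the box and the integrand is nonzero. Both sets have Haar measure $O(1/\Lambda)$ in $\RR^\times$. This is clear for bounded $\Lambda$, while for large $\Lambda$ they lie within $O(1/\Lambda)$ of $-1$. We insert their characteristic functions into \eqref{kap}. Then we apply Mellin inversion to the amplitude as a function of $(x,j,j',c)$, after attaching a redundant smooth dyadic cutoff in $c$. At bounded cost we are left with characters of $a,c,d$ times
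\[D\int f_1\Bigl(\frac{cx}d\Bigr)f_2\Bigl(\frac b{ax}\Bigr)\frac{dx}{|x|}=D\,(f_1*f_2)\Bigl(\frac{bc}{ad}\Bigr),\qquad|f_i|\leq\mathbf 1_{E_i}.\]
This has cost $O(D/\Lambda)$.

(c) We substitute $cx+d=v|d/a|^{1/2}$ and put $\xi=\operatorname{sgn}(d)|ad|^{-1/2}$. Then $v\asymp1$, and
\[\Bigl|\frac x{\gamma x}\Bigr|=\Bigl|\frac da\Bigr|\,e^{\xi\psi(v,\xi)},\qquad\psi(v,\xi)=\frac1\xi\log\frac{1-\xi v}{1+\xi/v}=-v-\frac1v+O(|\xi|).\]
The only critical point is $v=\sqrt{1+\xi^2}-\xi$. It is nondegenerate, and there $\xi\psi=-2\arsinh\xi$. The new amplitude and its derivatives in $v,\log|a|,\log|c|,\log|d|$ are $O(1/\Lambda)$, and the large parameter is $t|\xi|\asymp t/\Lambda\gg1$. By stationary phase with parameters \cite[Corollary 1.1.8]{So}, $\kappa$ equals $|d/a|^{it}e^{-2it\arsinh\xi}$ times a function whose derivatives of order at most $4$ in $\log|a|,\log|c|,\log|d|$ are $\ll D(t\Lambda)^{-1/2}$. Mellin inversion finishes the proof.
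\end{proof}

We can now dispose of the terms of $\Sigma$ with $abcd=0$, which occur only for $\de=1$. We shall always have $M\ll Q^{1/2}t^{1/3}$, and in view of \eqref{triv} we can assume that $M\leq Z$.

If $bc=0$, then $ad=\ell$. Expanding $\chi$ in \eqref{loc1} into additive characters, we see that $|\KK_1(\gamma)|$ is the absolute value of a Ramanujan sum, hence at most $(b+c,q)$. By Lemma~\ref{Larch}(a), these terms contribute
\begin{equation}\label{deg}\lle XD\bigl(q+(\rho+\rho^{-1})X^{1/2}/t\bigr)\lle XDq.\end{equation}
If $ad=0$, then $bc=-\ell$ and $a,d\ll X^{1/2}$. In the setting of Lemma~\ref{Larith} we have $\KK_1(\gamma)\lle kQ^{1/2}(a+d,Q)^{1/2}$, and these terms contribute
\[\lle XD\bigl(q+kQ^{1/2}X^{1/2}t^{-1/3}\bigr)\lle XDq.\]
There are $\lle1$ boxes. Therefore, in the setting of Theorem~\ref{Th2},
\begin{equation}\label{main2}|S|^2\lle M+\frac{QD}M+\frac{|\Sigma^*|}{kMX},\end{equation}
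where $\Sigma^*$ is the contribution to $\Sigma$ of a single box.

\section{Shifted convolution sums}\label{shift}

Put $Y=\de^2\Lambda^2X$. Let $|\alpha_m|,|\beta_n|\leq1$ be supported on nonzero integers $m,n\ll Y$ with $m_0\mid m$ and $n_0\mid n$. For coefficients $x_\ell$ as in \eqref{main}, extended by zero, we study
\[\mathcal D(E)=\sum_{m-n=\de^2\ell}\alpha_m\beta_nx_\ell E(m,n).\]

\begin{proposition}\label{Prop}
Let $Q$ be square-free and prime to $k$, and let $Q'\mid Q$. For $r\geq2$ we have
\[\mathcal D(E)\lle XY(m_0n_0)^{\frac1{4r}-\frac12}\,\Theta^{\frac1{2r}}\]
in each of the following two cases.

\textup{(a)} $E=H_{Q'}$, and $\Theta=X^{1-r}+Q'^{1/2}/Y+Q'^{-1/2}$.

\textup{(b)} $r=3$, $\Lambda_0\leq\Lambda\ll t$, the $\alpha_m$ are supported on $-m\asymp Y$,
\[E(m,n)=H_{Q'}(m,n)\exp\Bigl(\pm2it\arsinh\sqrt{(m-n)/|m|}\Bigr),\]
and, with $F=t/\Lambda$,
\[\Theta=X^{-2}+\Lambda^{-2}+(Q'F)^{1/2}/Y+(Q'F)^{-1/2}.\]
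\end{proposition}

The first step works for any kernel $E$. For $z\in\ZZ$ we consider the matrix
\[A_z=\bigl(x_{i-j}E(z+\de^2i,z+\de^2j)\bigr)_{1\leq i\leq3X,\ 1\leq j\leq X},\]
along with the vectors $\alpha^z=(\alpha_{z+\de^2i})_i$ and $\beta^z=(\beta_{z+\de^2j})_j$. Let $I$ be the shortest interval containing all $z$ with $\alpha^z\neq0$. Its length is $O(Y)$.

\begin{lemma}\label{Lblock}
We have
\[\mathcal D(E)\ll Y(m_0n_0)^{\frac1{4r}-\frac12}\biggl(\frac1Y\sum_{z\in I}\tr(A_zA_z^*)^r\biggr)^{\frac1{2r}}.\]
\end{lemma}

\begin{proof}
Every term of $\mathcal D(E)$ comes from exactly $X$ triples $(z,i,j)$, one for each $j$. Hence
\[X|\mathcal D(E)|\leq\sum_{z\in I}\|\alpha^z\|_2\|\beta^z\|_2\|A_z\|.\]
For $P=4r/(2r-1)\geq2$ we have
\[\sum_z\|\alpha^z\|_2^P\leq(3X)^{P/2}\sum_m|\alpha_m|^2\ll X^{P/2}Y/m_0,\]
and similarly for $\beta$. We apply H\"older's inequality with exponents $(P,P,2r)$, and note that $\|A_z\|^{2r}\leq\tr(A_zA_z^*)^r$.
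\end{proof}

\begin{lemma}\label{Lspace}
For any $\eta>0$, the system
\[\sum_{\nu=1}^3(\ell_\nu-\ell'_\nu)=0,\qquad U:=X^{-1/2}\Bigl|\sum_{\nu=1}^3\bigl(\sqrt{\ell_\nu}-\sqrt{\ell'_\nu}\bigr)\Bigr|\leq\eta\]
has $\ll X^\ep(X^3+\eta X^5)$ integer solutions in $[X,2X)^6$.
\end{lemma}

\begin{proof}
The points $(\sqrt{\ell/X},\ell/X)$ lie on the parabola and are $\gg1/X$ apart. By \cite[Theorem 2.2]{BD}, the exponential sum with these frequencies has sixth power mean $\ll X^{3+\ep}$ on discs of radius $\gg X^2$. This settles the case $\eta\leq X^{-2}$. For larger $\eta$ we sort the triples by the value of $\sum\ell_\nu$, and by the value of $\sum\sqrt{\ell_\nu/X}$ up to $X^{-2}$. Cauchy's inequality then shows that the count grows by a factor $O(\eta X^2)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop}]
By Lemma~\ref{Lblock}, it suffices to show that
\begin{equation}\label{trace}
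\sum_{z\in I}\tr(A_zA_z^*)^r=\sum_{i_1,j_1,\dots,i_r,j_r}\ \sum_{z\in I}\ \prod_{\nu=1}^rA_z(i_\nu,j_\nu)\overline{A_z(i_{\nu+1},j_\nu)}\lle X^{2r}Y\Theta,
\end{equation}
where $i_{r+1}=i_1$. We regard $(i_1,j_1,\dots,i_r,j_r)$ as a closed walk on $\ZZ$. Its steps $\ell_\nu=i_\nu-j_\nu$ and $\ell'_\nu=i_{\nu+1}-j_\nu$ lie in $[X,2X)$ and are prime to $q$. There are $O(X^{r+1})$ walks with at most $r+1$ distinct vertices. They contribute $\lle X^{r+1}Y$, which is admissible.

Any other walk has at least $r+1$ distinct undirected edges, so it uses some edge $\{v_0,v_1\}$ only once. For each further vertex $v$, let $v'=v_1$ if $v$ is adjacent to $v_0$, and $v'=v_0$ otherwise. Put
\[\Delta=\prod_{v\neq v_0,v_1}(v-v')\neq0.\]
If $p\mid Q$ and $p\nmid\Delta$, then no other vertex is congruent to $v_0$ modulo $p$, and no other neighbour of $v_0$ is congruent to $v_1$. Hence the edge is still used only once modulo $p$. Let $\mathcal H(z)$ be the product of the $2r$ factors $H_{Q'}$ along the walk. Lemma~\ref{Lhyp} and the Chinese remainder theorem give
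\[\sum_{z\bmod Q'}\mathcal H(z)e(hz/Q')\lle Q'^{1/2}(\Delta,Q)^{1/2}\qquad\text{for all }h.\]
Therefore, for any real function $f$,
\begin{equation}\label{compl}
\sum_{z\in I}\mathcal H(z)e(f(z))\lle\frac{(\Delta,Q)^{1/2}}{Q'^{1/2}}\,\mathcal B(f),\qquad
\mathcal B(f)=\sum_{h\bmod Q'}\biggl|\sum_{z\in I}e\Bigl(f(z)+\frac{hz}{Q'}\Bigr)\biggr|.
\end{equation}
We also have
\begin{equation}\label{gcd}\sum_{\text{walks}}(\Delta,Q)\lle X^{2r}.\end{equation}
To see this, we fix the position and the endpoints of the special edge. Then we sum $(v-v_0,Q)+(v-v_1,Q)$ over each remaining vertex $v\neq v_0,v_1$ separately.

In case (a) we have $f=0$ and $\mathcal B(0)\lle Y+Q'$, so \eqref{trace} follows.

In case (b) we have $-z\asymp Y$ on $I$, because $\de^2X=Y/\Lambda^2$ and $\Lambda$ is large. Each edge contributes a phase $\pm t/\pi$ times
\[\arsinh\sqrt{\frac{\de^2\ell}{|z+\de^2i|}}=\frac{\de\sqrt\ell}{|z|^{1/2}}+g(z),\qquad g''(z)\ll\Lambda^{-3}Y^{-2}.\]
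Let $U$ be as in Lemma~\ref{Lspace}, and let $U_0$ be a large constant times $X^{-2}+\Lambda^{-2}$. By that lemma, the walks with $U\leq U_0$ contribute $\lle X^6YU_0$, which is admissible.

For $U>U_0$ the total phase satisfies $|f''|\asymp FU/Y^2$. So $f'$ is monotonic, with values in an interval of length $O(FU/Y)$. There are $\ll1+Q'\min(1,FU/Y)$ residues $h$ for which $f'+h/Q'$ comes within $1/Q'$ of an integer. For each of them the second derivative test bounds the inner sum of $\mathcal B(f)$ by $O\bigl((FU)^{1/2}+Y(FU)^{-1/2}\bigr)$. By the Kusmin--Landau inequality, the other residues contribute $O(Q'\log2Q')$ in total. Hence
\[\mathcal B(f)\lle Q'F^{1/2}+Y(FU)^{-1/2}.\]
Lemma~\ref{Lspace} shows that the sum of $U^{-1}$ over these walks is $\lle X^6$. Now \eqref{compl}, \eqref{gcd} and Cauchy's inequality bound their contribution by
\[\lle X^6\bigl((Q'F)^{1/2}+Y(Q'F)^{-1/2}\bigr).\]
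This proves \eqref{trace}.
\end{proof}

\section{Optimizing parameters}\label{opt}

We split $\Sigma^*$ according to the greatest common divisors in Lemma~\ref{Larith}, and we separate variables by Lemmata~\ref{Larith} and \ref{Larch}. After grouping $m=ad$ and $n=bc$, the divisor bound leads us to sums $\mathcal D(E)$.

Let $Q_0=Q/Q'$. Then $m_0n_0\leq Q_0^2$, and $\Theta$ is at most $Q_0^{1/2}$ times its value at $Q'=Q$. Since
\[(Q'm_0n_0)^{\frac12}(m_0n_0)^{\frac1{4r}-\frac12}Q_0^{\frac1{4r}}\leq Q'^{\frac12}Q_0^{\frac3{4r}}\leq Q^{\frac12},\]
the resulting bound is largest for $m_0=n_0=1$ and $Q'=Q$.

\begin{proof}[Proof of Theorem~\ref{Th2}\textup{(a)}]
We take $\tau=t$, so that $D=1$. Lemma~\ref{Larch}(b) and Proposition~\ref{Prop}(a) give
\[\frac{\Sigma^*}{kMX}\lle\frac{Q^{1/2}\de\Lambda X}M\biggl(X^{1-r}+\frac{Q^{1/2}}{\de^2\Lambda^2X}+Q^{-1/2}\biggr)^{\frac1{2r}}.\]
The right hand side increases with $X\leq M^2$ and with $\de\Lambda\ll K$. If $KM\leq Q^{1/2}$, then \eqref{main2} becomes
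\[|S|^2\lle\frac QM+Q^{\frac12}KM^{\frac1r}+Q^{\frac12+\frac1{4r}}(KM)^{1-\frac1r}.\]
We choose
\[M=\min\Bigl\{\bigl(Q^{1/2}/K\bigr)^{\frac r{r+1}},\ Q^{\frac14}K^{-\frac{r-1}{2r-1}}\Bigr\}.\]
As $K\leq Q^{1/2}$, we have $1\leq M\leq Q^{1/2}/K$. The first term dominates, and $|S|^2\lle Q/M$ is the required bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th2}\textup{(b)}]
The assumptions allow us to choose $1\leq\tau\leq t$ with
\[k\tau\asymp C^{5/19},\qquad QD\asymp C^{14/19},\qquad\tau\gg C^{3/19}.\]
We take $M\asymp C^{3/38}$. Then $M\ll Q^{1/2}t^{1/3}$, because $Qt\gg C^{17/19}$. Moreover,
\begin{equation}\label{sizes}QD/M\asymp C^{25/38},\qquad B:=(QD)^{1/2}k\tau M\asymp C^{25/38+1/19}.\end{equation}

If $\Lambda<\Lambda_0$, we estimate $\Sigma^*$ trivially. By Lemmata~\ref{Larith} and \ref{Larch}(a), each term is
\[\lle(k/\de)Q^{1/2}(m,Q)^{1/2}(n,Q)^{1/2}D\,(t|n|/Y)^{-1/3}.\]
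Summing by Cauchy's inequality, we get $\Sigma^*\lle(k/\de)Q^{1/2}Dt^{-1/3}XY$. Hence
\[\frac{\Sigma^*}{kMX}\lle Bt^{1/6}\tau^{-3/2}\ll BC^{1/6-9/38}\ll BC^{-1/19}.\]

If $\Lambda\geq\Lambda_0$, then Lemma~\ref{Larch}(c) and Proposition~\ref{Prop}(b) give
\[\frac{\Sigma^*}{kMX}\lle\frac{Q^{1/2}D\de\Lambda^{3/2}X}{t^{1/2}M}\biggl(X^{-2}+\Lambda^{-2}+\frac{(Qt/\Lambda)^{1/2}}{\de^2\Lambda^2X}+\Bigl(\frac{Qt}\Lambda\Bigr)^{-1/2}\biggr)^{1/6}.\]
The right hand side increases with $X\leq M^2$, $\de\leq k$ and $\Lambda\ll\tau$. So it is
\[\ll B\biggl(M^{-4}+\tau^{-2}+\frac{(QD)^{1/2}}{(k\tau M)^2}+(QD)^{-1/2}\biggr)^{1/6}\ll BC^{-1/19}.\]
In both cases \eqref{main2} and \eqref{sizes} yield $|S|^2\lle C^{25/38}$.
\end{proof}

\section{Prime power moduli}\label{powers}

In this section we prove Theorem~\ref{Th1}(c). Implied constants may now depend on $p$ and $s$, and we can assume that $q=p^\nu$ is large. We apply \eqref{main} with a divisor $k\asymp q^{5/19}$, with $D=1$, and with $M=q^{3/38}$. By \eqref{triv} we can assume that $M\leq Z$. The entries of $\gamma^\flat$ are bounded, so $m=ad$ and $n=bc$ are $O(Y)$, where $Y=\de^2X$.

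\emph{Case 1: $\de=1$.} By \eqref{deg}, the terms with $bc=0$ contribute $\lle Q/M\asymp q^{25/38}$ to $|S|^2$. For the others we shift $u$ in \eqref{loc1} by multiples of $p^{\lceil\nu/2\rceil}$. This restricts the sum to the roots of $acu^2-2bcu+bd$ modulo $p^{\lfloor\nu/2\rfloor}$. The discriminant is $-4bc\ell$, and $0<|bc|\ll q^{3/19}$. Hence Hensel's lemma allows only $O(|bc|^{1/2})$ roots, and $\KK_1(\gamma)\ll(qX)^{1/2}$. There are $\lle X^2$ such terms, so they contribute $\lle q^{1/2}M^2/k\ll q^{1/2}$ to $|S|^2$.

\emph{Case 2: $\de>1$.} There is a unit $\theta\in\ZZ_p$ such that $\chi(1+y)=e(\theta\log(1+y)/q)$ for $p\mid y$. We evaluate \eqref{loc2}, a sum to the modulus $F=q/\de$, by $p$-adic stationary phase \cite[Lemmata 12.2 and 12.3]{IK}. The critical points are nondegenerate, and they are given by
\[A,B=-\de v^2\mp v\sqrt{1+\de^2v^2},\qquad v\in\ZZ_p,\quad v^2=-\ell/m.\]
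At such a point $(1-\de A)/(1-\de B)=\exp(2\arsinh\de v)$. Therefore
\[\KK_\de(\gamma)=F^{1/2}\chi(-a)\bar\chi(d)\sum_{v^2=-\ell/m}\varepsilon(v)\,e\Bigl(\frac{2\theta\arsinh\de v}q\Bigr),\]
where $\varepsilon(v)$ has modulus $1$ and depends on $v$ only modulo $p$.

We fix the residues $\ell\equiv\ell_*$, $m\equiv m_*$ and that of $v$ modulo $p$. Then $v$ is a fixed unit times $(\ell/\ell_*)^{1/2}(m/m_*)^{-1/2}$, the square roots being taken in $1+p\ZZ_p$. By Lemma~\ref{Larch}(b), it remains to bound $F^{1/2}\mathcal D(E)$. Here $E$ is the last exponential when $m\equiv m_*$, and zero otherwise.

We apply Lemma~\ref{Lblock} with $r=3$, and expand the trace as in \eqref{trace}. To each walk we attach
\[U=\sum_{j=1}^3\bigl((\ell_j/\ell_*)^{1/2}-(\ell'_j/\ell_*)^{1/2}\bigr)\in\ZZ_p.\]
Lemma~\ref{Lspace} remains valid with the condition $|U|_p\leq\eta$. Indeed, if $X\leq p^b<pX$, then the numbers $u=(\ell/\ell_*)^{1/2}$ are distinct modulo $p^b$. By decoupling for the parabola over $\mathbb Q_p$ \cite{GLY}, the congruences $\sum_j(u_j-u'_j)\equiv\sum_j(u_j^2-u_j'^2)\equiv0\pmod{p^{2b}}$ have $\ll X^{3+\ep}$ solutions among them. The rest of the proof is unchanged. In particular, the walks with $|U|_p\leq X^{-2}+\de^{-2}$ contribute $\lle X^6Y(X^{-2}+\de^{-2})$ to the sum of traces.

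For the other walks the sum over $z\equiv m_*\pmod p$ has summand $e(\varphi(z)/F)$, where
\[\varphi(z)=\theta'U(z/m_*)^{-1/2}+\de^2g(z).\]
Here $\theta'$ is a unit, and $g$ has Taylor coefficients in $\ZZ_p$. Since $|U|_p>\de^{-2}$ and $p\geq5$, the function $\varphi/U$ has integral Taylor coefficients, and its second derivative is a unit. So the summand has period $F'=F|U|_p>q/k^3$. By stationary phase, its complete sums against additive characters modulo $F'$ are $O(F'^{1/2})$. Completing the sum over $z\in I$, we bound it by $\lle F'^{1/2}+YF'^{-1/2}$. The sum of $|U|_p^{-1/2}$ over these walks is $\lle X^6$, and we arrive at
\[\frac\Sigma{kMX}\lle\frac{F^{1/2}Y}{kM}\Bigl(X^{-2}+\de^{-2}+\frac{F^{1/2}}Y+F^{-1/2}\Bigr)^{1/6}.\]
The right hand side increases with $\de\leq k$ and $X\leq M^2$. Hence it is $\ll Q^{1/2}kMq^{-1/19}\asymp q^{25/38}$, and Theorem~\ref{Th1}(c) follows.\qed

\section{Bounds for hypergeometric sums}\label{hyper}

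It remains to prove the estimate for complete sums that was used in Section~\ref{shift}. The argument is a variant of the Goursat--Kolchin--Ribet criterion of Katz \cite{Ka}.

\begin{lemma}\label{Lhyp}
The function $H_p$ is real, and $|H_p|\leq2$. Let $(a_j,b_j)$, $1\leq j\leq2r$, be pairs of distinct elements of $\mathbb F_p$. If the set $\{a_1,b_1\}$ differs from $\{a_j,b_j\}$ for all $j>1$, then for any $h$,
\[\sum_{z\bmod p}e(hz/p)\prod_{j=1}^{2r}H_p(z+a_j,z+b_j)\ll_r p^{1/2}.\]
\end{lemma}

\begin{proof}
Let $x=n/m\neq0,1$. The substitution $x_1=y_1/u$, $x_2=xuy_2$ shows that
\[\sum_{\substack{x_1,x_2,y_1,y_2\in\mathbb F_p^\times\\ x_1x_2=xy_1y_2}}\bar\chi(y_1)\chi(y_2)\,e\Bigl(\frac{x_1+x_2-y_1-y_2}p\Bigr)=\chi(-1)p^{3/2}H_p(m,n).\]
The left hand side is unchanged when $\chi$ is replaced by $\bar\chi$, so $H_p$ is real. It is the hypergeometric sum attached to the disjoint pairs of characters $(1,1)$ and $(\chi,\bar\chi)$.

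By \cite[Theorem 8.4.2]{Ka}, $\pm H_p$ is the trace function in $x$ of a sheaf $\mathcal F$ with the following properties. It is lisse of rank $2$ on $\mathbb P^1\setminus\{0,1,\infty\}$, tame, pure of weight $0$, and geometrically irreducible. Its local monodromies at $0$ and $\infty$ are not scalar, and one of them is unipotent. In particular, $|H_p|\leq2$. The geometric monodromy group is irreducible and has a nontrivial unipotent element, so it contains $\SL_2$. The same is then true of each of its closed nonscalar normal subgroups.

Let $\mathcal F_j$ be the pullback of $\mathcal F$ under $z\mapsto(z+b_j)/(z+a_j)$. Its finite singularities are $-a_j$ and $-b_j$. Let $\mathcal U$ be the affine line with all these points removed. In the geometric fundamental group of $\mathcal U$, let $I_a$ and $I_b$ be the closed normal subgroups generated by inertia at $-a_1$ and at $-b_1$.

On $\mathcal F_1$, the images of $I_a$ and $I_b$ both have Zariski closure containing $\SL_2$. Hence so does the image of the commutator subgroup $[I_a,I_b]$. For $j>1$, at least one of $I_a$ and $I_b$ acts trivially on $\mathcal F_j$, and both act trivially on the Artin--Schreier sheaf $\mathcal L$ of $e(hz/p)$. Since $[I_a,I_b]\subseteq I_a\cap I_b$, the sheaf $\mathcal L\otimes\mathcal F_1\otimes\dots\otimes\mathcal F_{2r}$ has no nonzero coinvariants under $[I_a,I_b]$.

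So $H_c^2$ of this sheaf on $\mathcal U$ vanishes. By the Grothendieck--Ogg--Shafarevich formula, $H_c^1$ has dimension $O_r(1)$. The lemma now follows from Deligne's theorem on weights \cite{De}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BH1} V. Blomer, G. Harcos, \emph{Hybrid bounds for twisted $L$-functions}, J. Reine Angew. Math. 621 (2008), 53--79.
\bibitem{BH2} V. Blomer, G. Harcos, \emph{Twisted $L$-functions over number fields and Hilbert's eleventh problem}, Geom. Funct. Anal. 20 (2010).
\bibitem{BM} V. Blomer, D. Mili\'cevi\'c, \emph{$p$-adic analytic twists and strong subconvexity}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{BP} V. Blomer, A. Pascadi, \emph{Bilinear forms with Kloosterman sums via quadratic characters}, arXiv:2607.24311.
\bibitem{BI} E. Bombieri, H. Iwaniec, \emph{On the order of $\zeta(\frac12+it)$}, Ann. Scuola Norm. Sup. Pisa 13 (1986).
\bibitem{BD} J. Bourgain, C. Demeter, \emph{The proof of the $l^2$ decoupling conjecture}, Ann. of Math. 182 (2015).
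\bibitem{By} V. A. Bykovski\u\i, \emph{A trace formula for the scalar product of Hecke series and its applications}, Zap. Nauchn. Sem. POMI 226 (1996).
\bibitem{CI} J. B. Conrey, H. Iwaniec, \emph{The cubic moment of central values of automorphic $L$-functions}, Ann. of Math. 151 (2000).
\bibitem{De} P. Deligne, \emph{La conjecture de Weil II}, Publ. Math. IH\'ES 52 (1980).
\bibitem{FS} Y. Fan, Q. Sun, \emph{A Bessel $\de$-method and hybrid bounds for $\GL_2$}, Q. J. Math. 73 (2022).
\bibitem{FKM} \'E. Fouvry, E. Kowalski, P. Michel, \emph{Algebraic twists of modular forms and Hecke orbits}, Geom. Funct. Anal. 25 (2015).
\bibitem{GLQ} Z. Gao, S. Luo, Z. Qi, \emph{Hybrid Weyl-type bound for $p$-power twisted $\GL(2)$ $L$-functions}, arXiv:2303.03744.
\bibitem{GJ} S. Gelbart, H. Jacquet, \emph{A relation between automorphic representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ec. Norm. Sup\'er. 11 (1978).
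\bibitem{Go} A. Good, \emph{The square mean of Dirichlet series associated with cusp forms}, Mathematika 29 (1982).
\bibitem{GLY} S. Guo, Z. K. Li, P.-L. Yung, \emph{Improved discrete restriction for the parabola}, Math. Res. Lett. 30 (2023).
\bibitem{Ha} G. Harcos, \emph{New bounds for automorphic $L$-functions}, Ph.D. thesis, Princeton University, 2003.
\bibitem{HL} J. Hoffstein, P. Lockhart, \emph{Coefficients of Maass forms and the Siegel zero}, Ann. of Math. 140 (1994).
\bibitem{HMSS} R. Holowinsky, R. Munshi, P. Sharma, J. Streipel, \emph{Sub-Weyl bound for $\GL(2)$ via trivial delta}, preprint, 2025.
\bibitem{IK} H. Iwaniec, E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc., 2004.
\bibitem{JM} M. Jutila, Y. Motohashi, \emph{Uniform bound for Hecke $L$-functions}, Acta Math. 195 (2005).
\bibitem{Ka} N. M. Katz, \emph{Exponential sums and differential equations}, Princeton Univ. Press, 1990.
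\bibitem{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. 2010.
\bibitem{LM} Y. Lin, P. Michel, \emph{On algebraic twists with composite moduli}, arXiv:2304.08149.
\bibitem{So} C. D. Sogge, \emph{Fourier integrals in classical analysis}, Cambridge Univ. Press, 1993.
\bibitem{Ya} L. Yang, \emph{Relative trace formula and twisted $L$-functions: the Burgess bound}, arXiv:2305.10719.
\end{thebibliography}

\end{document}
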